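\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{thm_Main}}
\newtheorem*{factorthm}{Theorem \ref{thm_OneFactor}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
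\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\scc}{\mathrm{sc}}

\begin{document}

\title{A common rational form for the $\ell$-adic monodromy representations of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textsc{Abstract}\end{center}
{\small We show that the connected $\ell$-adic monodromy groups of a $g$-dimensional abelian variety over a number field, together with their actions on the Tate modules, all arise by extension of scalars from one reductive subgroup of $\GL_{2g}$ defined over $\Q$. No prime $\ell$ is excluded, and no assumption is made on the endomorphisms or on the reductions of the variety.}

\section{Introduction}
Let $A$ be an abelian variety of dimension $g$ over a number field $K\subset\C$. For a prime $\ell$, let $G_\ell$ be the identity component of the Zariski closure of the image of $\Gal(\overline K/K)$ in $\GL(V_\ell(A))$. The Mumford-Tate conjecture predicts that all the $G_\ell$ come from the Mumford-Tate group of $A$. In particular, the representations $G_\ell\hookrightarrow\GL(V_\ell(A))$ should be independent of $\ell$, in the sense that they should have a common form over $\Q$. The main result of this paper is that they do:

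\begin{mainthm}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$. There is a connected reductive subgroup $H$ of $\GL_{2g,\Q}$ such that, for every prime $\ell$, some $\Q_\ell$-linear isomorphism $\Q_\ell^{2g}\cong V_\ell(A)$ identifies $H\otimes\Q_\ell$ with $G_\ell$. Moreover, $H$ can be chosen so that its commutant in $M_{2g}(\Q)$ is isomorphic to $\End(A_{\overline K})\otimes\Q$.
\end{mainthm}

The study of this problem starts with Serre \cite{Serre}, who showed that the rank and the formal character of $G_\ell$ do not depend on $\ell$. Larsen and Pink \cite{LP92} obtained finer results for $\ell$ in a set of density one. When $\End(A_{\overline K})=\Z$, Pink \cite[Theorem 5.13]{Pink} constructed a common form for a density one set of primes. The closest earlier result is due to Hui \cite[\S1.2.2]{Hui}. He reaches all primes under three assumptions: $\End(A_{\overline K})=\Z$, the ordinary places of $A$ have positive density, and the root system of $G_\ell$ is determined by the formal character. Theorem \ref{thm_Main} removes all three. We do not show that $H$ is the Mumford-Tate group, and so we do not prove the Mumford-Tate conjecture.

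Two difficulties have to be overcome. The first is that Frobenius eigenvalues do not determine the root system: the spin representations of $\operatorname{Spin}_{2a+1}\times\operatorname{Spin}_{2b+1}$ and of $\operatorname{Spin}_{2a+2b+1}$, for instance, have the same formal character. We remove this ambiguity by showing that $G_\ell$ splits as a product only where the Mumford-Tate group does:

\begin{factorthm}
Let $G$ be the Mumford-Tate group of $A$ and $\ell$ be a prime. For every simple factor of $G^{\ad}\otimes\Qlb$ there is exactly one simple factor of $G_\ell^{\der}\otimes\Qlb$ that maps nontrivially to it.
\end{factorthm}

The proof, prepared in sections \ref{sect_Lemmas} and \ref{sect_Commuting}, is a transcendence argument. If there were two such factors, one would provide an endomorphism of a reduction of $A$, and the other would provide infinitely many isogenous varieties whose reductions retain that endomorphism. We construct a Siegel modular form of high level that vanishes at too many of them. The idea of proving Tate-type statements with auxiliary functions goes back to the Chudnovskys \cite{CC}, and \'etale covers of large degree are used to produce auxiliary sections in \cite{ELV}. Our zero estimate combines the descending chain argument of \cite{Philippon} with a study of Hecke-stable subvarieties in the spirit of \cite{EY}.

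In section \ref{sect_Factors} we add a consequence of Faltings' theorem, close to the arguments used for products in \cite{Lombardo} and \cite{Commelin}, and a theorem of Kisin and Zhou \cite{KZ}. Together they show that the root datum of $G_\ell$, with its Galois action, is independent of $\ell$.

The second difficulty is to glue the resulting inner forms in such a way that the \emph{representation} is also defined over $\Q$. This is done in section \ref{sect_Rational}. As in \cite{Hui}, we use the freedom to choose the form at the real place. For a reducible representation, however, this one choice must satisfy the global reciprocity law and also give the correct real type to every constituent. We show that these requirements are always compatible.

\section{Preliminaries}
\subsection{Notation}
We regard $\Qb$ as a subfield of $\C$. If $G$ is a connected reductive group, $G^{\der}$ is its derived group, $G^{\ad}$ its adjoint group, and $G^{\scc}$ the simply connected cover of $G^{\der}$. The letter $\lambda$ denotes an embedding $\Qb\hookrightarrow\Qlb$, which we use to extend scalars from $\Qb$ to $\Qlb$. None of our statements is affected by a finite extension of $K$.

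\subsection{The Mumford-Tate group}
Let $V=H_1(A(\C),\Q)$, let $h$ be its Hodge structure and $G\subset\GL(V)$ its Mumford-Tate group, and set $\fg=\Lie G^{\der}$. Every $\Q$-simple ideal of $\fg$ is an absolutely simple algebra over a totally real field, and none of them is compact. Write $\fg\otimes\Qb=\bigoplus_j\fg_j$ with $\fg_j$ simple. The group $G^{\ad}_\R$ is an inner form of a compact group, so complex conjugation fixes each index $j$ and sends each irreducible representation of $\fg_j$ to its dual. We refer to \cite{Deligne79} for these facts.

\begin{definition}
A \textbf{constituent} is an isomorphism class of irreducible subrepresentations of $V\otimes\Qb$ under $G$. Its restriction to $\bigoplus_j\fg_j$ is a tensor product of irreducible representations of the $\fg_j$, and we call the nontrivial ones \textbf{tensor factors}. We regard a tensor factor as an isomorphism class of representations of $\fg\otimes\Qb$, so that it determines the index $j$.
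\end{definition}

The set of tensor factors is stable under $\Gal(\Qb/\Q)$ and under duality.

\subsection{Known results on the groups $G_\ell$}

\begin{theorem}{(Deligne \cite[Proposition 6.2]{Deligne82}, Faltings \cite{Faltings})}\label{thm_Faltings}
For every abelian variety over a finitely generated subfield of $\C$, the group $G_\ell$ is a reductive subgroup of $G\otimes\Q_\ell$, and the two groups have the same commutant in $\End(V\otimes\Q_\ell)$.
\end{theorem}

Thus the constituents remain irreducible and pairwise nonisomorphic under $G_\ell$, the tensor factors remain irreducible under $\Lie G_\ell^{\der}$, and the centralizer of $G_\ell$ in $G$ is the center of $G$.

\begin{theorem}{(Pink, \cite[Theorem 5.10 and Corollary 5.11]{Pink})}\label{thm_Pink}
The group $G_\ell\otimes\Qlb$ is generated by cocharacters whose weights on $V\otimes\Qlb$ lie in $\{0,1\}$. Each of its simple factors is of classical type and acts on $V\otimes\Qlb$ through trivial and minuscule representations.
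\end{theorem}

Let $v$ be a place of good reduction, of residue characteristic $p$, and let $\pi_v$ be the Frobenius endomorphism of the reduction. We denote by $T_v$ the $\Q$-algebraic subgroup of $\Q[\pi_v]^\times$ generated by $\pi_v$.

\begin{theorem}\label{thm_Frobenius}
After a finite extension of $K$, the Galois action factors through $G_\ell$ for all $\ell$ and the following hold:
\begin{enumerate}
\item (Serre \cite{Serre}, cf.\ \cite[Theorem 1.2]{LP97}) for $v$ in a set of density one, $T_v\otimes\Q_\ell$ is a maximal torus of $G_\ell$ for every $\ell\neq p$;
\item (Kisin, Zhou \cite[Theorem 1.1]{KZ}) if $p$ is odd, there is a Galois-stable semisimple conjugacy class in $G(\Qb)$ whose extension to $\Qlb$ contains the Frobenius at $v$ for every $\ell\ne p$.
\end{enumerate}
\end{theorem}

We call $v$ \textbf{generic} if $p$ is odd and the conclusion of (1) holds for $v$.

\begin{theorem}{(Wintenberger, \cite{Wintenberger})}\label{thm_Wintenberger}
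For almost all $\ell$ the group $G_\ell$ extends to a reductive group scheme over $\Z_\ell$, and in particular is quasi-split.
\end{theorem}

\section{Preliminary lemmas}\label{sect_Lemmas}
In this section we fix distinct primes $p,\ell$ and an integer $n\ge3$ prime to $p\ell$. Let $\cA$ be the moduli scheme over $\Z_{(p)}$ of principally polarized abelian varieties of some dimension $g'\geq2$ with level $n$ structure, and let $\omega$ be the Hodge line bundle. For $Q=\ell^k$ let $\cA_Q\to\cA$ be the finite \'etale cover whose fiber over $C$ is the set of isomorphisms $\eta:(\Z/Q)^{2g'}\to C[Q]$. A \emph{form of weight $D$} is a section of $\omega^D$. We write $h_{\mathrm F}$ for the stable Faltings height. Implied constants never depend on $k$.

\subsection{Forms of small weight and height}

\begin{lemma}\label{lemma_Monomials}
Fix a point $B\in\cA(\C)$. For every $k\ge1$ there is a set $\mathcal M_Q$ of forms on $\cA_Q$, of a common weight $D=O(k^2)$, with the following properties.
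\begin{enumerate}
\item Given $b$ points of $\cA_Q(\C)$ above $B$, there are $b$ elements of $\mathcal M_Q$ whose restrictions to this set of points are linearly independent.
\item Let $f$ be a sum of at most $Q^{4g'^2}$ elements of $\pm\mathcal M_Q$. Let $y=(C,\eta)$ be a point of $\cA_Q$ over a number field $L$ with $f(y)\ne0$. Then
\[
\frac1{[L:\Q]}\sum_w \operatorname{ord}_w f(y)\,\log Nw\ \ll\ k^2\max\{1,h_{\mathrm F}(C)\},
\]
where $w$ runs over the places above $p$ at which $C$ has good reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be a symmetric, rigidified, relatively very ample line bundle on the universal abelian scheme. Since $\omega$ is ample, for some $e>0$ there are sections $s_0,\dots,s_N$ of $\mathcal L\otimes\omega^e$ that embed every fiber in $\mathbb P^N$. Write $Q^2=c_0^2+\dots+c_4^2$ with integers $c_i$ and $c_0=1$. Let $a_1,\dots,a_m$, with $m=10g'k$, be the list of the vectors $c_i\ell^j\mathbf e$, where $0\le i\le4$, $0\le j<k$ and $\mathbf e$ is a standard basis vector of $(\Z/Q)^{2g'}$.

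For a $Q$-torsion section $P$ the bundle $\bigotimes_i(c_iP)^*\mathcal L\cong(QP)^*\mathcal L$ is trivial. Hence a monomial of multidegree $(\kappa,\dots,\kappa)$ in the coordinates of $\eta(a_1),\dots,\eta(a_m)$ is a form of weight $D=e\kappa m$. We take for $\mathcal M_Q$ the set of these monomials, with $\kappa$ chosen as follows.

Let $\eta\neq\eta'$ be level structures on $B$. For some $i$ the difference $\eta(a_i)-\eta'(a_i)$ has exact order $\ell$. By compactness of $B(\C)$, unit vectors of $\C^{N+1}$ representing two points with such a difference have inner product at most $1-\delta$ in absolute value, where $\delta>0$ depends only on $B$ and $\ell$. Choose $\kappa=O(k)$ with $(1-\delta)^\kappa<Q^{-4g'^2}$. The Gram matrix of the unit vectors representing the tensors $\bigotimes_i\eta(a_i)^{\otimes\kappa}$ is then diagonally dominant. These vectors are therefore linearly independent, which gives (1).

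By the Silverman-Tate estimate \cite[Theorem A.1]{DGH} and Faltings' comparison of $h_{\mathrm F}$ with a Weil height on $\cA$ \cite{Faltings}, the image in $\mathbb P^N$ of a torsion point of $C$ has Weil height $\ll\max\{1,h_{\mathrm F}(C)\}$. The product formula now gives (2), because $\kappa m=O(k^2)$ and the sections $s_i$ have no common zero over $\Z_{(p)}$.
\end{proof}

\subsection{Counting vanishing conditions}

\begin{lemma}\label{lemma_Conditions}
Let $Z$ be an integral closed subscheme of $\cA\otimes\mathbb F_p$. There is a constant $c_Z$ with the following property. Let $Z'$ be an irreducible component of the preimage of $Z$ in $\cA_Q$, of degree $b$ over $Z$, and let $D,T\ge1$. Then the forms of weight $D$ that vanish to order at least $T$ at every point of $Z'$ form a submodule of $H^0(\cA_Q,\omega^D)$ of colength at most $c_Z\,b\,(D+T)^{c_Z}$.
\end{lemma}

Orders of vanishing are taken in the regular scheme $\cA_Q$, so $p$ counts as a local parameter.

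\begin{proof}
By \cite[Theorem 38.3]{Nagata} it suffices to impose the condition at the generic point $\zeta'$ of $Z'$. Let $\overline\cA$ be a smooth projective toroidal compactification with normal crossings boundary \cite{FC}, and let $\mathcal B$ be the integral closure of its structure sheaf in $\cA_Q$. Koecher's principle, applied to the coefficients of a characteristic polynomial, shows that every form of weight $D$ is a section of $\mathcal B\otimes\omega^D$.

The boundary components have generic points of characteristic zero, so Abhyankar's lemma \cite[XIII, \S5]{SGA1} applies. \'Etale locally, $\mathcal B$ is thus a product of algebras having as a basis the monomials $q_1^{\beta_1}\cdots q_s^{\beta_s}$, where $q=q_1\cdots q_s$ is an equation of the boundary and $\beta\in[0,1)^s$ runs over a subgroup of $(\Q/\Z)^s$ of order prime to $p$. It follows that $\mathcal B$ is locally free and that its dual under the trace pairing lies in $q^{-1}\mathcal B$.

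Cover the closure $\overline Z$ by finitely many affine opens $\operatorname{Spec}R$ of $\overline\cA$ on which $\omega$ is trivial and the boundary has an equation $q$. Fix one of them. Let $\fp\subset R$ be the prime of $Z$, of height $r$, and let $R'$ be the ring of sections of $\mathcal B$. By prime avoidance we can choose $t_1,\dots,t_r\in\fp$ that generate $\fp R_\fp$ and such that the ideal $(t)$ has height $r$. Choose a multiple $c\in R\setminus\fp$ of $q$ such that $c\fp\subset(t)$ and such that $c$ multiplies the normalization of $R/\fp$ into $R/\fp$. These choices do not depend on $Q$. We have
\begin{equation}\label{eq_Symbolic}
c^j\,(\fp^jR_\fp\cap R)\subset(t)^j.
\end{equation}
Indeed, $(t)^j$ has no embedded primes, and $c$ belongs to the localization of $(t)$ at each minimal prime other than $\fp$.

Let $e\in R'_\fp/\fp R'_\fp$ be the idempotent of $\zeta'$. For $x\in R'$ the trace of $ex$ is integral over $R/\fp$. Therefore $x\mapsto c\operatorname{Tr}(ex)$ takes values in $R/\fp$ and lifts to a linear form $R'\to R$. This form is represented by an element of $q^{-1}R'$, so some $\varepsilon\in R'$ reduces to $c^2e$.

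Now let $f\in R'$ vanish to order at least $j$ at $\zeta'$. Then $\varepsilon^jf\in\fp^jR'_\fp$. By \eqref{eq_Symbolic} and the projectivity of $R'$ we can write $c^j\varepsilon^jf=\sum_{|\alpha|=j}f_\alpha t^\alpha$ with $f_\alpha\in R'$. The coefficients of the degree $j$ term of $f$ at $\zeta'$ are thus the restrictions to $Z'$ of the elements $c^{-3j}f_\alpha$.

Fix bases of the conormal space and of $\omega$ at the generic point of $Z$. The changes of basis on our finitely many opens have fixed poles. Hence there is a very ample divisor $E$ on the normalization of $\overline Z$, independent of $Q$, such that the above coefficients are sections of the pullback of $\mathcal O((D+j)E)$ to the normalization of $\overline Z$ in the function field of $Z'$. On a projective variety of dimension $d$, an ample and globally generated bundle satisfies $h^0\le\deg+d$. This space of sections therefore has dimension $\ll b(D+j)^{\dim Z}$ over $\mathbb F_p$. Summing over all $\alpha$ with $|\alpha|<T$ proves the lemma.
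\end{proof}

\subsection{A zero estimate}\label{sect_Zero}
Let $\fs$ be a $\Q$-simple ideal of $\fg$, absolutely simple over the totally real field $F_0$. Let $F\ne\Q$ be a totally real number field containing $F_0$. For $F_0\subset F'\subset F$ set $\fs_{F'}=\fs\otimes_{F_0}F'$. The algebra $\fs_F$ is an ideal of $\fg\otimes F$, so it acts on $V\otimes F$. Its $G$-stable $\Q$-subspaces are of the form $\fs\otimes_{F_0}I$ with $I$ an $F_0$-subspace of $F$. Consequently \emph{the nonzero $G$-stable $\Q$-subalgebras of $\fs_F$ are the $\fs_{F'}$}. There are finitely many of them, and each is its own normalizer.

Let $X\ne0$ be a nilpotent element of $\fs_F\otimes\Q_\ell$, and let $F'$ be minimal with $X\in\fs_{F'}\otimes\Q_\ell$. Let $M$ be the simply connected $\Q$-group with Lie algebra $\fs_{F'}$, and set
\[
x(t)=\exp(tX)\in M(\Q_\ell)\qquad(t\in\Q_\ell).
\]
The Hodge structure $V\otimes F$ is polarized by the trace of a polarization of $V$, and this form is preserved by $M$. A self-dual lattice $\Lambda\subset V\otimes F$ defines a principally polarized abelian variety $B$ isogenous to a power of $A$. We take $g'=\dim B$ and fix a symplectic basis of $\Lambda$. The orbit $\cD=M(\R)h$ is a Hermitian symmetric subdomain of Siegel space, of dimension $d>0$.

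Choose a compact open subgroup $U=U^\ell U_\ell$ of $M(\mathbb A_f)$ that preserves $\Lambda\otimes\widehat\Z$ and acts trivially modulo $n$. We take $U_\ell=\exp\mathfrak k$, where $\mathfrak k$ is a small lattice with $[\mathfrak k,\mathfrak k]\subset\ell^2\mathfrak k$, so that $U_\ell$ is torsion-free. Let $U(Q)$ be the subgroup of $U$ acting trivially modulo $Q$. By strong approximation the variety
\[
S_Q=M(\Q)\backslash\cD\times M(\mathbb A_f)/U(Q)
\]
is connected. It has a finite unramified map to $\cA_Q\otimes\C$. The point $y_t=[h,x(t)]$ maps to the variety $B_t$, isogenous to $B$, whose $\ell$-adic Tate module is $x(t)(\Lambda\otimes\Z_\ell)$, with the level structure given by $x(t)$.

The degree of an $e$-dimensional subvariety of $S_Q$ is its degree for $\omega$, computed on the Baily-Borel compactification. It is a positive integer, and it equals the volume for the $e$-th power of the invariant Chern form \cite{Mumford}.

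\begin{lemma}\label{lemma_Zero}
There is a constant $C$ with the following property. Let $k\ge1$, and let $f$ be a form of weight $D\le Q$ on $\cA_Q$ that does not vanish identically on $S_Q$. Then $f(y_t)\ne0$ for some $t$ with $|t|\le\ell^{Ck}$.
\end{lemma}

\begin{proof}
Let $a$ be a large integer, independent of $k$ and $f$, and put $r_j=a^jk$ for $0\le j\le d$. Suppose by contradiction that $f(y_t)=0$ whenever $|t|\le\ell^{r_d}$.

Let $Y_j$ be the set of common zeros of the translates $(z,m)\mapsto f(z,mx(s))$ with $|s|\le\ell^{r_j}$. These translates are forms of weight $D$ and level $\ell^{O(r_j)}$. By B\'ezout's theorem, the irreducible components of $Y_j$ at this level have total degree at most $\ell^{c_1r_j}$, with $c_1$ independent of $a$.

For $|t|\le\ell^{r_d}$ the slice $Y_j(t)=\{z\in\cD:(z,x(t))\in Y_j\}$ is a proper analytic subset containing $h$. Let $e_j$ be the maximum over $t$ of its dimension at $h$. Since $d>e_0\ge\dots\ge e_d\ge0$, there is a $j$ with $e_j=e_{j+1}=:e$. Put $r=r_j$. Choose $t_0$ and an irreducible component $W\ni h$ of $Y_{j+1}(t_0)$ of dimension $e$. For $t$ in the ball $I=\{|t-t_0|\le\ell^{ar}\}$ we have $Y_{j+1}(t_0)=Y_{j+1}(t)\subset Y_j(t)$, so $W$ is also an irreducible component of $Y_j(t)$. The image $W_t$ of $W\times\{x(t)\}$ in $S_1$ is therefore a closed subvariety, and
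\begin{equation}\label{eq_Degrees}
\text{the distinct varieties }W_t\ (t\in I)\text{ have total degree at most }\ell^{c_1r}.
\end{equation}

Let $\Gamma=M(\Q)\cap U^\ell$ and $\Xi=M(\Q_\ell)/U_\ell$. The map $\cD\times\Xi\to S_1$ is a Galois covering with group $\Gamma$. Let $\Delta\subset\Gamma$ be the stabilizer of $W$, and $\Delta_\xi$ the stabilizer of $\xi\in\Xi$ in $\Delta$. For every $\xi$ the image of $W\times\{\xi\}$ is a component of a Hecke translate of $W_{t_0}$, and has degree $\vol(\Delta_\xi\backslash W)$. Two elements of $\Xi$ give the same image if and only if they lie in the same $\Delta$-orbit.

\smallskip
Suppose first that $\Delta$ is relatively compact in $M(\Q_\ell)$. There are finitely many conjugacy classes of maximal compact subgroups, so $\Delta$ has an orbit of size $O(1)$ on $\Xi$. The ratio $\vol(\Delta_\xi\backslash W)/\#(\Delta\xi)$ does not depend on $\xi$, and is therefore $\gg1$. By \eqref{eq_Degrees}, the number of cosets $x(t)U_\ell$ with $t\in I$ is then $\ll\ell^{c_1r}$. This number is $\gg\ell^{ar}$, which is absurd for large $a$.

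\smallskip
Suppose now that $\Delta$ is not relatively compact. Then $e>0$, since the elements of $M(\Q)$ fixing $h$ centralize $G$ and so are finite in number. Let $\Delta_0$ be the stabilizer of $x(t_0)U_\ell$ in $\Delta$, and let $M_W$ be the identity component of its Zariski closure. This is the connected monodromy group of $W_{t_0}$. By the Deligne-Andr\'e theorem \cite[Theorem 1]{Andre} it is normalized by the generic Mumford-Tate group of $W$, which contains $G$. Moreover, $W$ lies in $\cD_W=M_W(\R)h$ \cite[\S3]{Moonen}. Hence $\Lie M_W=\fs_{F''}$ for a field $F''\subset F'$.

The group $\Delta$ commensurates $\Delta_0$, so it normalizes $M_W$, and $\Delta_1=\Delta\cap M_W$ has index $O(1)$ in $\Delta$. Since $\Delta_1$ is unbounded, $\Delta_0\cap\Delta_1$ has infinite index in it. As $\Delta_0\backslash W$ has finite volume, the image of $\Delta_1$ in $\operatorname{Aut}(\cD_W)$ is not discrete. The Lie algebra of its closure is normalized by a Zariski dense subgroup, so it is a nonzero ideal. Thus $W$ is stable under a noncompact simple factor of $M_W(\R)$. Because $M_W$ is $\Q$-simple, the orbits of this factor are dense in the arithmetic quotients of $\cD_W$. As $W_{t_0}$ is closed, we get $W=\cD_W$.

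Since $e<d$ we have $F''\neq F'$, so $X$ does not normalize $\fs_{F''}\otimes\Q_\ell$. Let $w$ span the top exterior power of $\fs_{F''}$. The polynomial $t\mapsto x(-t)w$ is not constant, so $\|x(-t)w\|\gg\ell^{ar}$ for some $t\in I$, where the norm is the one defined by $\mathfrak k$. On the other hand, $\Delta_1=M_W(\Q)\cap U^\ell$ is dense in $M_W(\Q_\ell)$ by strong approximation, whence
\[
\deg W_t\ \gg\ \vol\bigl(M_W(\Q_\ell)\cap x(t)U_\ell x(t)^{-1}\bigr)^{-1}\ \gg\ \|x(-t)w\|.
\]
For the last inequality, note that the group in parentheses is the exponential of the lattice $(\fs_{F''}\otimes\Q_\ell)\cap\operatorname{Ad}x(t)\,\mathfrak k$, that the exponential preserves volume there, and that the volume of this lattice is proportional to $\|x(-t)w\|^{-1}$. There are only finitely many $F''$, so this contradicts \eqref{eq_Degrees} for large $a$.
\end{proof}

\section{Galois conjugates of an endomorphism of the reduction}\label{sect_Commuting}
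Let $v\nmid\ell$ be a place of good reduction of $A$, of residue characteristic $p$. We fix an extension $\bar v$ of $v$ to $\overline K$, so that the endomorphisms of the geometric reduction $A_{\bar v}$ act on $V\otimes\Q_\ell$.

\begin{theorem}\label{thm_Commuting}
Let $\fs$ and $F$ be as in section \ref{sect_Zero}. Let $u\in\End(A_{\bar v})\otimes F$, and let $X\in\fs_F\otimes\Q_\ell$ be nilpotent. If $X$ commutes with $\gamma u\gamma^{-1}$ for all $\gamma\in G_\ell(\Q_\ell)$, then it does so for all $\gamma\in G(\Q_\ell)$.
\end{theorem}

\begin{proof}
Suppose that the conclusion fails. Then $X\neq0$, and we use the notation of section \ref{sect_Zero}. After scaling, $X$ preserves $\Lambda\otimes\Z_\ell$ and $u$ is an endomorphism of $B_{\bar v}$.

\smallskip
We first spread out the varieties $S_Q$. The image of $S_1$ in $\cA\otimes\C$ contains a dense set of points isogenous to $B$, so it is defined over $\Qb$. So is $S_1$, which is finite \'etale over the normalization of this image. Enlarging $K$, we may assume that $S_1$ and $y_0$ are defined over $K$, that $B$ is $K$-isogenous to a power of $A$, and that Galois acts through $G_\ell$.

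Let $\cG\subset\GL(\Lambda\otimes\Z_\ell)$ be the image of the arithmetic fundamental group $\pi_1(S_1,y_0)$. It is a compact $\ell$-adic Lie group, generated by the images of $U_\ell$ and of $\Gal(\overline K/K)$. Let $\cG_Q$ be its reduction modulo $Q$. Let $\mathcal S$ be the normalization of $\cA\otimes\mathcal O_{K,(v)}$ in $S_1$. Since $\mathcal S$ is normal, the connected component $\mathcal S_Q$ of $\mathcal S\times_\cA\cA_Q$ through $y_0$ is a $\cG_Q$-torsor over $\mathcal S$. Its generic fiber is irreducible over $K$ and has $S_Q$ as a geometric component.

\smallskip
Next we show that the reductions of the points $y_t$ occupy a small part of $\mathcal S_Q$. Consider the analytic function
\[
\phi(\gamma)=[X,\gamma^{-1}u\gamma]\qquad(\gamma\in\cG).
\]
Let $\mathfrak n$ be the ideal of $\Lie M\otimes\Q_\ell$ generated by $X$. It is stable under the connected groups $M$ and $G$, and hence under $\cG$. If $\phi$ vanished near some $\gamma_0$, then $\gamma_0^{-1}u\gamma_0$ would commute with the $M$-conjugates of $X$, which span $\mathfrak n$. Then $u$ would commute with $\mathfrak n$, and so with all $G$-conjugates of $X$, against our assumption. Thus $\phi$ vanishes on no nonempty open set. By Weierstrass preparation and compactness, there is a $c>0$ such that the set $\{\gamma:\phi(\gamma)\equiv0\bmod Q\}$ has Haar measure $O(Q^{-c})$.

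Every place of $\overline K$ above $v$ has the form $\sigma\bar v$ with $\sigma\in\Gal(\overline K/K)$. The operator $\sigma u\sigma^{-1}$ is an endomorphism of the reduction of $B$ at this place. It commutes with $x(t)$, so it is also an endomorphism of the reduction of $B_t$, and its matrix in the basis given by $x(t)$ is again $\sigma u\sigma^{-1}$. Its Rosati norm is that of $u$.

Endomorphisms of this Rosati norm are parametrized by a scheme that is finite over the special fiber of $\mathcal S$. Let $\mathcal E$ be the union of the connected components that contain one of the points just described. Along each of them the matrix of the universal endomorphism is well defined up to conjugation by $\cG$, and is conjugate to $u$. On $\mathcal E\times_{\mathcal S}\mathcal S_Q$ this matrix is locally constant modulo $Q$. Let $\mathcal E_Q$ be the open and closed subscheme where it commutes with $X$ modulo $Q$. The degree of $\mathcal E_Q$ over $\mathcal E$ is $O(Q^{-c}\,\#\cG_Q)$.

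The image $Z_Q$ of $\mathcal E_Q$ in $\cA_Q$ contains the reduction of every $y_t$ at every place above $v$. It is a union of irreducible components of the preimages of finitely many fixed subvarieties of $\cA\otimes\mathbb F_p$, namely the images of the irreducible components of $\mathcal E$. The sum of the degrees of these components is $O(Q^{-c}\,\#\cG_Q)$.

\smallskip
We can now construct the auxiliary form. Let $D=O(k^2)$ be as in lemma \ref{lemma_Monomials}, and put $T=\lfloor Q^{c'}\rfloor$ with $c'>0$ small. By lemma \ref{lemma_Conditions}, for large $k$ the forms of weight $D$ vanishing to order $T$ along $Z_Q$ form a subgroup of index less than $2^{\#\cG_Q}$. Choose $\#\cG_Q$ elements of $\mathcal M_Q$ that are linearly independent on the fiber of $\mathcal S_Q$ over $y_0$. By the pigeonhole principle, a nontrivial combination $f$ of them, with coefficients in $\{0,\pm1\}$, vanishes to order $T$ along $Z_Q$. The form $f$ is nonzero on the generic fiber of $\mathcal S_Q$, which is irreducible over $K$, so it is nonzero on $S_Q$.

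Let $C$ be the constant of lemma \ref{lemma_Zero}, and let $|t|\le\ell^{Ck}$. There is an isogeny $B\to B_t$ of degree $\ell^{O(k)}$, so $h_{\mathrm F}(B_t)\le O(k)$. The image of $y_t$ in $\cA_Q$ is defined over a subfield of $K(B[\ell^\infty])$, which is unramified at $v$, and $\operatorname{ord}_wf(y_t)\ge T$ at every place $w$ above $v$. If $f(y_t)$ were nonzero, lemma \ref{lemma_Monomials} would give $T=O(k^3)$, which is false for large $k$. Hence $f(y_t)=0$ for all $|t|\le\ell^{Ck}$, contradicting lemma \ref{lemma_Zero}.
\end{proof}

\section{The root datum of $G_\ell$}\label{sect_Factors}
\subsection{Simple factors}

\begin{theorem}\label{thm_OneFactor}
Let $G$ be the Mumford-Tate group of $A$ and $\ell$ be a prime. For every simple factor of $G^{\ad}\otimes\Qlb$ there is exactly one simple factor of $G_\ell^{\der}\otimes\Qlb$ that maps nontrivially to it.
\end{theorem}

\begin{proof}
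Fix $\lambda$ and an index $j$. There is at least one such factor, because the centralizer of $G_\ell$ in $G$ is central. Suppose that two distinct simple ideals $\mathfrak n_1,\mathfrak n_2$ of $\Lie G_\ell\otimes\Qlb$ project nontrivially, hence injectively, to $\fg_j\otimes\Qlb$. Write $\fg_j=\fs\otimes_{F_0}\Qb$, with $\fs$ a $\Q$-simple ideal of $\fg$.

Choose a generic place $v\nmid\ell$, and let $u_0\in\mathfrak n_1$ be the differential of a coroot with respect to $T_v$. It is an integral combination of the primitive idempotents of $\Q[\pi_v]\otimes\Qb$. These idempotents are defined over a CM field, and complex conjugation permutes them in the same way as the Rosati involution. As $u_0$ is skew for the Rosati involution, $u=\sqrt{-1}\,u_0$ lies in $\Q[\pi_v]\otimes F$ for a totally real field $F$.

Let $X$ be a nonzero nilpotent element in the projection of $\mathfrak n_2$ to $\fg_j\otimes\Qlb$. By Krasner's lemma and weak approximation, we can enlarge the totally real field $F$ so that $F\neq\Q$, $F\supset F_0$, and $X$ is defined over the completion $F_\lambda$. We view $X$ as an element of $\fs_F\otimes\Q_\ell$ whose components at the other places above $\ell$ are zero.

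The $\lambda$-components of the $G_\ell$-conjugates of $u$ lie in $\mathfrak n_1$, so they commute with $X$. By theorem \ref{thm_Commuting}, $u_0$ commutes with all $G(\Q_\ell)$-conjugates of $X$. These span $\fg_j\otimes\Qlb$, so $u_0$ projects to zero in this algebra, a contradiction.
\end{proof}

The next proposition plays the role that Faltings' theorem plays for products in \cite[Theorem 4.1]{Lombardo}. As in \cite{Commelin}, we use Deligne's construction \cite[\S2.3]{Deligne79} to obtain abelian varieties to which that theorem can be applied.

\begin{proposition}\label{prop_Twins}
Two tensor factors $\rho,\rho'$ that become isomorphic on $\Lie G_\ell^{\der}\otimes\Qlb$, for some $\lambda$, are equal.
\end{proposition}

\begin{proof}
The isomorphism classes $\rho,\rho'$ are defined over a CM field, and every Brauer class of a number field is split by a cyclotomic extension. We can therefore realize them on vector spaces $P,P'$, of a common dimension $m$, over a Galois CM field $E$. Fix a CM type of $E$.

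Let $\mu\in\fg\otimes\C$ be the projection of the differential of the Hodge cocharacter. In the decomposition $P\otimes_\Q\C=\bigoplus_{\sigma:E\to\C}P_\sigma$ every summand is a tensor factor. So either $\mu$ has on $P_\sigma$ the two eigenvalues $-\nu_\sigma$ and $1-\nu_\sigma$, with $0<\nu_\sigma<1$, or it acts as zero. In the second case we put $\nu_\sigma=1$ if $\sigma$ is in the CM type and $\nu_\sigma=0$ otherwise. Since $\bar\mu=-\mu$, we always have $\nu_\sigma+\nu_{\bar\sigma}=1$.

With $\nu=(\nu_\sigma)\in E\otimes\C$, the idempotent $\mu+\nu$ defines on $P$ a Hodge structure of type $\{(-1,0),(0,-1)\}$. It factors through the group generated by $G^{\scc}$ and the torus $\{z\in E^\times:z\bar z\in\Q^\times\}$. The Weil operator induces a Cartan involution on this group modulo scalars, so the Hodge structure is polarizable \cite[\S1.1]{Deligne79}. Thus $P=H_1(C,\Q)$ for a complex abelian variety $C$ with an action of $E$ up to isogeny, and $\sigma$ has multiplicity $m\nu_\sigma$ in $\Lie C$. Define $\nu'$ and $C'$ in the same way. The Mumford-Tate algebra of $A\times C\times C'$ is contained in
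\begin{equation}\label{eq_Algebra}
\fg\oplus\Lie Z(G)\oplus E\oplus E,
\end{equation}
where $\fg$ acts diagonally. It projects onto $\Lie G$, so it contains $\fg$.

Choose models over a finitely generated field containing $K$ and $E$. By theorem \ref{thm_Faltings} the $\ell$-adic monodromy algebra lies in \eqref{eq_Algebra} tensored with $\Q_\ell$. After a finite extension, the Galois modules $P_\lambda=P\otimes_{E,\lambda}\Qlb$ and $P'_\lambda$ therefore differ by a character. The same holds after specializing to a number field. For each embedding of that field in $\Qlb$, the Hodge-Tate weights of $P_\lambda$ and of $P'_\lambda$ then agree up to a shift. These weights are $0$ and $1$, and as the embedding varies the multiplicities of the weight $1$ run over the pairs $(m\nu_\sigma,m\nu'_\sigma)$ \cite{Fontaine}. Hence $\nu_\sigma=\nu'_\sigma$ unless both lie in $\{0,1\}$, and in that case they agree by construction.

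Since $\nu=\nu'$, we may replace $E\oplus E$ in \eqref{eq_Algebra} by its diagonal. The given isomorphism $P_\lambda\cong P'_\lambda$ is then equivariant for the $\ell$-adic monodromy algebra. By theorem \ref{thm_Faltings} it is equivariant for the Mumford-Tate algebra, and in particular for $\fg$.
\end{proof}

\subsection{Independence of $\ell$}

\begin{proposition}\label{prop_RootDatum}
There is a based root datum $\Psi$ with a continuous action of $\Gal(\Qb/\Q)$, and an equivariant rule attaching a dominant weight to every constituent and a dominant weight $\varpi_\rho$ of the root system to every tensor factor $\rho$, such that the following hold:
\begin{enumerate}
\item for every $\ell$ there are an embedding $\lambda$ and a $\Gal(\Qlb/\Q_\ell)$-equivariant isomorphism of $\Psi$ with the based root datum of $G_\ell$, under which these weights become the highest weights of the restrictions of the constituents and of the tensor factors;
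\item complex conjugation acts on the root system of $\Psi$ as the opposition involution.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v$ be a generic place and $T=T_v$. By theorem \ref{thm_Frobenius}(2) there is an embedding $T_{\Qb}\to G_{\Qb}$, with Galois-stable conjugacy class, whose extension along any $\lambda\nmid p$ is conjugate to the embedding given by Frobenius. Every constituent thus has a set of weights in $X^*(T)$, and every tensor factor $\rho$ has a set of weights $\Omega_\rho\subset X^*(T)\otimes\Q$. These sets do not depend on $\lambda$, and their formation is Galois-equivariant.

We claim that the roots of $G_\ell$, viewed in $X^*(T)$ through $\lambda$, do not depend on $\lambda$ either. By theorems \ref{thm_OneFactor} and \ref{thm_Pink}, each $\Omega_\rho$ is the set of weights of a minuscule representation of a single classical simple factor $N$, and every simple factor arises in this way. It is enough to recover the roots of $N$ from $\rho$ and $\Omega_\rho$.

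The short roots are determined by the formal character, as in \cite[\S4]{LP90}. In our case they are the edge vectors of the convex hull of $\Omega_\rho$. For simply laced types this holds because every edge joins a weight to one of its reflections. For types $B_n$ and $C_n$ the convex hull is a cube and a cross-polytope respectively, and the assertion is clear. There are now three cases.
\begin{itemize}
\item The short roots form a reducible system $nA_1$. Then $N$ is of type $B_n$, and its long roots are the sums of two nonproportional short roots.
\item We have $\Omega_\rho=\{\pm\epsilon_1,\dots,\pm\epsilon_n\}$, with $n\geq3$ and the $\epsilon_i$ linearly independent. Then $N$ is of type $C_n$ or $D_n$ (where $D_3=A_3$) according as it preserves an alternating or a symmetric form. Proposition \ref{prop_Twins}, applied to $\rho$ and its dual, shows that $\rho$ itself preserves a form, necessarily the same one. Its parity, which does not involve $\lambda$, decides whether the $\pm2\epsilon_i$ are roots.
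\item In all other cases $N$ is simply laced.
\end{itemize}
This proves the claim. The coroots are determined as well: if $\chi$ is a weight of a constituent, then $\langle\chi,\alpha^\vee\rangle$ is $1$, $-1$ or $0$ according as $\chi-\alpha$, $\chi+\alpha$ or neither is a weight of that constituent.

We have obtained a root datum on $X^*(T)$. It is Galois-stable, because it is the same for $\lambda$ and for $\lambda\circ\sigma$. Let $\Psi_v$ be the associated based root datum. It satisfies (1) for all $\lambda\nmid p$. It satisfies (2) because the roots are ratios of Frobenius eigenvalues, which complex conjugation inverts.

It remains to treat $\ell=p$. First choose a generic place $v'$, of residue characteristic $p'$, and let $L$ be the field cut out by the Galois action on $\Psi_{v'}$. Then choose $v$ so that $p\ne p'$ splits completely in $L$. By (1), the fields cut out by $\Psi_v$ and $\Psi_{v'}$ have the same split primes with finitely many exceptions, so they are equal. A third prime gives an isomorphism $\Psi_v\cong\Psi_{v'}$ respecting the distinguished weights. The decomposition groups at $p$ act trivially on both sides, so property (1) at $p$ passes from $\Psi_{v'}$ to $\Psi=\Psi_v$.
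\end{proof}

\section{Construction of the rational form}\label{sect_Rational}
Let $H^*$ be the quasi-split $\Q$-group defined by $\Psi$. Let $Z$ be the center of $H^{*,\scc}$ and $Z^*$ its character group. Inner forms of $H^*$ over a field $k$ of characteristic zero are given by classes $c\in H^1(k,H^{*,\ad})$, which have a boundary $\delta c\in H^2(k,Z)$. We shall use three standard facts.

\begin{enumerate}
\item[(a)] (Tits \cite{Tits}) An irreducible representation over $\bar k$ of a connected reductive $k$-group, whose isomorphism class has field of definition $k'$, has a \emph{Tits class} in $\operatorname{Br}(k')$. This is the class of the central simple algebra in which the representation can be realized over $k'$. A representation over $\bar k$ with Galois-stable isomorphism class descends to $k$ if and only if the multiplicity of each irreducible summand is divisible by the index of its Tits class. The descent is unique, and its commutant is determined by the Tits classes and the multiplicities. For the inner form given by $c$, the Tits class is $\chi_*\delta c$ (with a suitable sign convention), where $\chi\in Z^*$ is the central character.

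\item[(b)] (Kottwitz \cite[Proposition 2.6]{Kottwitz}) A family of classes $c_w\in H^1(\Q_w,H^{*,\ad})$, indexed by the places of $\Q$ and almost all trivial, comes from a global class if and only if $\sum_w\inv_w(\chi_*\delta c_w)=0$ for every Galois-invariant $\chi\in Z^*$.

\item[(c)] Every homomorphism $Z^*[2]\to\frac12\Z/\Z$ is of the form $\chi\mapsto\inv_\infty(\chi_*\delta c_\infty)$ for some $c_\infty\in H^1(\R,H^{*,\ad})$. Indeed, by proposition \ref{prop_RootDatum}(2) complex conjugation acts on $Z^*$ as $-1$, so $H^2(\R,Z)$ is dual to $Z^*[2]$. For the same reason $H^{*,\scc}_\R$ has a compact maximal torus. The $H^2$ of this torus vanishes, so $\delta$ is surjective.
\end{enumerate}

\begin{theorem}\label{thm_Main}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$. There is a connected reductive subgroup $H$ of $\GL_{2g,\Q}$ such that, for every prime $\ell$, some $\Q_\ell$-linear isomorphism $\Q_\ell^{2g}\cong V_\ell(A)$ identifies $H\otimes\Q_\ell$ with $G_\ell$. Moreover, $H$ can be chosen so that its commutant in $M_{2g}(\Q)$ is isomorphic to $\End(A_{\overline K})\otimes\Q$.
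\end{theorem}

\begin{proof}
Proposition \ref{prop_RootDatum} presents each $G_\ell$ as the inner form of $H^*$ given by a class $c_\ell$. By theorem \ref{thm_Wintenberger}, almost all $c_\ell$ are trivial.

Distinct constituents receive distinct weights in $\Psi$ by theorem \ref{thm_Faltings}, and distinct tensor factors receive distinct weights by proposition \ref{prop_Twins}. Each of these representations therefore has the same field of definition as its weight. Moreover, a Tits class is unchanged by a restriction that preserves irreducibility. Hence:
\begin{equation}\label{eq_Tits}
\begin{minipage}{0.82\textwidth}
at every place above $\ell$, the Tits class for $G$ of a constituent or of a tensor factor equals the Tits class for $G_\ell$ of the corresponding weight.
\end{minipage}
\end{equation}

Let $\mathcal R$ be the set of self-dual tensor factors. For $\rho\in\mathcal R$ the field of definition $F_\rho\subset\Qb$ is totally real. Let $\beta_\rho\in\operatorname{Br}(F_\rho)$ be the Tits class of $\rho$ for $G^{\scc}$, and let $b_\rho\in\frac12\Z/\Z$ be its invariant at the inclusion $F_\rho\subset\R$. Let $\chi_\rho\in Z^*[2]$ be the class of $\varpi_\rho$.

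\smallskip
\emph{The $\chi_\rho$, for $\rho\in\mathcal R$, are linearly independent over $\mathbb F_2$.} The group $Z^*$ is a direct sum over the simple factors of the root system, and the minuscule weights of a factor correspond bijectively to the nonzero elements of its summand. So the $\chi_\rho$ are distinct and nonzero, and each lies in one summand. The $2$-torsion of a summand has order at most $2$, except in type $D_n$ with $n\ge4$ even. A linear relation would thus force the standard representation and both half-spin representations of such a factor to occur. By theorem \ref{thm_Pink}, some nonzero rational cocharacter would have at most two weights on each of the three. The standard representation forces it to be $(\pm a,\dots,\pm a)$, and it then has at least three weights on one of the half-spin representations. This is a contradiction.

\smallskip
\emph{There is a homomorphism $z:Z^*[2]\to\frac12\Z/\Z$ such that}
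\[
z(\chi_\rho)=b_\rho\quad(\rho\in\mathcal R),\qquad z(\chi)=-\sum_\ell\inv_\ell(\chi_*\delta c_\ell)\quad(\chi\text{ Galois-invariant}).
\]
Invariant characters are killed by $2$, since complex conjugation acts as $-1$. Each formula therefore defines a linear form on a subspace of $Z^*[2]$, and we must check that the two agree on the intersection. By linear independence, an invariant character in the span of the $\chi_\rho$ is a sum over a Galois-stable subset of $\mathcal R$. So it suffices to treat $\chi=\sum_{\rho'}\chi_{\rho'}$, where $\rho'$ runs over the orbit of some $\rho$. This character is the composite of the map $Z\to\operatorname{Res}_{F_\rho/\Q}\mathbb G_m$ defined by $\chi_\rho$ with the norm. The norm induces corestriction on Brauer groups, which preserves local invariants. Using \eqref{eq_Tits} and the reciprocity law for $\beta_\rho$ we find
\[
\sum_\ell\inv_\ell(\chi_*\delta c_\ell)=\sum_{w\text{ finite}}\inv_w\beta_\rho=-\sum_{w\text{ real}}\inv_w\beta_\rho=-\sum_{\rho'}b_{\rho'},
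\]
as required.

\smallskip
Choose a class $c_\infty$ inducing $z$, by (c). By (b) there is an inner form $H$ of $H^*$ over $\Q$ with local classes $c_\ell$ and $c_\infty$. We thus have isomorphisms $H\otimes\Q_\ell\cong G_\ell$ that induce the given isomorphisms of based root data.

Consider a constituent, with field of definition $E$. We compare its Tits class for $G$ with the Tits class for $H$ of its weight. The two agree at the finite places of $E$ by \eqref{eq_Tits}. To compare them at a real place we may, after Galois conjugation, assume that this place is the inclusion $E\subset\R$. The constituent is then fixed by complex conjugation, so its tensor factors $\rho_1,\dots,\rho_s$ are self-dual. Its invariant for $G$ is $\sum_ib_{\rho_i}$, and its invariant for $H$ is $z(\sum_i\chi_{\rho_i})$, which is the same. The two classes in $\operatorname{Br}(E)$ agree at all places, so they are equal.

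Form the representation of $H_{\Qb}$ whose highest weights are those attached to the constituents, with the same multiplicities as in $V$. Since $V$ is defined over $\Q$ as a representation of $G$, fact (a) shows that this representation descends to $\Q$, and that its commutant is isomorphic to $\End_G(V)=\End(A_{\overline K})\otimes\Q$. It becomes isomorphic to $V_\ell(A)$ over $\Qlb$, and hence over $\Q_\ell$ by uniqueness of descent. In particular it is faithful, and it gives the required embedding $H\subset\GL_{2g,\Q}$.
\end{proof}

\begin{remark}
Theorem \ref{thm_Main} holds over every finitely generated field of characteristic zero. Indeed, an abelian variety over such a field has a specialization over a number field with the same groups $G_\ell$ for all $\ell$ at once \cite{Serre,Hui12}, and hence with the same geometric endomorphism algebra.
\end{remark}

\end{document}
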